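\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{assum}[thm]{Assumption}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{eg}[thm]{Example}
\def\R{\mathbb R}\def\E{\mathbb E}\def\P{\mathbb P}\def\Q{\mathbb Q}\def\T{\mathbb T}
\def\cP{\mathcal P}\def\cK{\mathcal K}\def\cG{\mathcal G}\def\cL{\mathcal L}
\def\cF{\mathcal F}\def\cR{\mathcal R}
\def\sA{\mathsf A}\def\sM{\mathsf M}\def\sD{\mathsf D}\def\sL{\mathsf L}
\def\e{\varepsilon}\def\om{\omega}\def\f{\varphi}

\title{Monotone schemes for path-dependent PDEs:\\ convergence and sharp error estimates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
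We prove a convergence theorem for monotone schemes for fully nonlinear, possibly degenerate, path-dependent PDEs. It needs neither the strengthened monotonicity nor the equicontinuity assumed by Ren and Tan, and the comparison principle is proved instead of assumed. Consistency has to be uniform on bounded sets, and we show that pointwise consistency is not enough. For Bellman equations with Lipschitz data we estimate the error of an arbitrary monotone scheme. For the usual schemes with time step $h$, it lies between $-Ch^{1/4}\log^{3/4}(1/h)$ and $Ch^{1/4}$. The exponent is optimal, and the logarithm disappears for PDEs and for data that are Lipschitz in an $L^2$ norm. This improves the order $1/8$ known for particular path-dependent schemes, and the order $1/10$ of Barles and Jakobsen for PDEs.
\end{abstract}

\section{Introduction}

The theorem of Barles and Souganidis \cite{BS} says that a monotone, consistent and stable scheme converges whenever the limiting PDE satisfies a comparison principle. It gives no rate. For degenerate Bellman equations with Lipschitz data, Krylov's method of shaking the coefficients \cite{Kr00} bounds the error on one side, by $h^{1/4}$ for the usual schemes with time step $h$. On the other side, the best bound we know of for general monotone schemes is the $h^{1/10}$ of Barles and Jakobsen \cite{BJ}, which is still the exponent in recent work such as \cite{XY}. The two-sided order $1/4$ has required a special structure of the scheme; see \cite{Kr05} and the introduction of \cite{BJ}.

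Non-Markovian control problems and games lead to path-dependent PDEs (PPDEs), whose viscosity theory was initiated in \cite{EKTZ,ETZ}. Their state space is not locally compact, so the argument of \cite{BS} does not carry over. Convergence theorems were obtained by Zhang and Zhuo \cite{ZZ} and then by Ren and Tan \cite{RT}, whose result is our starting point. It assumes that the scheme is monotone with respect to a discrete nonlinear expectation, that the numerical solutions are uniformly equicontinuous, and that comparison holds. Ren and Tan also point out the difficulty of extending Krylov's method to PPDEs. Rates are known for smooth solutions \cite{ZZ}, and of order $1/8$ for particular control schemes \cite{Dol,Tan}.

We have two objectives. Theorem \ref{thm:cv} gives convergence under ordinary monotonicity and boundedness, for general, possibly non-convex, equations with data continuous in the supremum norm. Theorem \ref{thm:rate} shows that, for Bellman equations, Krylov's one-sided rate holds on both sides for every monotone scheme, up to a logarithmic factor on one side. This factor is absent for PDEs, where the result is optimal and closes the gap in \cite{BJ} for schemes in one-step form.

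Both proofs use the minimax theorem to extract a controlled chain in the spirit of \cite{KD} from the scheme. For the difficult side of the error estimate, we steer this chain along a given controlled diffusion, although its transition laws may depend arbitrarily on its past. We choose the control from a noisy observation of the chain, and let the innovation process drive the diffusion. The noise gives the smoothness needed for Lindeberg's replacement method, which yields an entropy bound and then a bound on the tracking error. The links between entropy, filtering and transport behind this argument go back to Duncan \cite{Dun} and Talagrand \cite{Tal}. Related observation processes are used for central limit theorems in \cite{EMZ}.

Section \ref{sec:prel} fixes the notation. Section \ref{sec:main} states the results and compares them with earlier work. Section \ref{sec:ex} treats classical schemes and two counterexamples, and Section \ref{sec:proofs} contains the proofs.

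\section{Preliminaries}\label{sec:prel}

Fix $T,L>0$. Let $\Omega$ be the space of continuous paths $[0,T]\to\R^d$ starting at $0$, with canonical process $B$. We write $\om^t:=\om_{t\wedge\cdot}$ and
\[
\|\om\|:=\max_{t\le T}|\om_t|,\qquad \|\om\|_2^2:=|\om_T|^2+\int_0^T|\om_t|^2dt .
\]
The set $\Theta:=[0,T]\times\Omega$ carries the distance $|t-s|+\|\om^t-\tilde\om^{s}\|$, points at distance zero being identified. The concatenation at time $t$ is denoted by $\om\otimes_t\om'$, and $u^\theta_s:=u(t+s,\om\otimes_tB)$ for $\theta=(t,\om)$. Matrices carry the Frobenius norm, and $\gamma:\gamma':=\mathrm{Tr}(\gamma\gamma')$. Set
\[
\cK:=\{(b,\Sigma):|b|\le L,\ 0\le\Sigma\le LI\},\qquad
\cG(z,\gamma):=\max_{(b,\Sigma)\in\cK}\big(b\cdot z+\tfrac12\Sigma:\gamma\big).
\]
Let $\cP$ be the set of laws under which $B$ is a semimartingale whose drift and quadratic variation have a density $(b_t,\Sigma_t)\in\cK$. For $\f$ in $C_b^\infty$, the space of functions on $\R^d$ that are bounded together with all their derivatives, put $\cL^{b,\Sigma}\f:=b\cdot D\f(0)+\frac12\Sigma:D^2\f(0)$.

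For $h=T/n\le1/2$, let $t_k:=kh$ and $\Theta_h:=\{t_0,\dots,t_n\}\times\Omega$. A sequence $(X_k)$ is identified with its linear interpolation on this grid, and $\Delta X_k:=X_{k+1}-X_k$. The path $\om\oplus_kx$ equals $\om$ up to $t_k$, moves linearly by $x$ on $[t_k,t_{k+1}]$, and then stays constant.

\section{Convergence of monotone schemes for PPDEs}\label{sec:main}

\subsection{Viscosity solutions}

We consider the equation
\begin{equation}\label{ppde}
-\partial_tu-G(\cdot,u,\partial_\om u,\partial^2_{\om\om}u)=0\ \text{ on }[0,T)\times\Omega,\qquad u(T,\cdot)=\xi .
\end{equation}

\begin{assum}\label{as:G}
The functions $\xi$ and $G$ are continuous, and $\xi$ and $G(\cdot,0,0,0)$ are bounded. Moreover:

(i) $G(\theta,y,z,\gamma)-G(\theta,y',z',\gamma')\le L|y-y'|+\cG(z-z',\gamma-\gamma')$.

(ii) For $\om,\om'$ in any compact set and $y$ in any bounded set, there is a modulus $\rho$ such that
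\[
G(t,\om,y,z,\gamma)-G(t,\om',y,z,\gamma')\le\rho\big(\kappa r^2+(1+|z|)r\big),\qquad r:=\|(\om-\om')^t\|,
\]
whenever $\kappa>0$ and $\gamma x\cdot x-\gamma'x'\cdot x'\le\kappa|x-x'|^2$ for all $x,x'\in\R^d$.
\end{assum}

Item (ii) is the structure condition of \cite{CIL}, in a path form like that of \cite{TZ}. For $L$ large, the assumption covers the Isaacs nonlinearities
$\inf_{a'}\sup_a\{\frac12\sigma\sigma^\top:\gamma+b\cdot z+F(\theta,y,\sigma^\top z)\}$.
It suffices that, uniformly in the controls, $b$ and $\sigma$ are bounded, continuous and Lipschitz in $\om$, $F(\cdot,0,0)$ is bounded, and $F$ is Lipschitz in its last two variables and continuous in $\theta$ uniformly in them.

The following is the definition of \cite{RT}, applied to semicontinuous functions. Let $H_\delta:=\delta\wedge\inf\{s:|B_s|\ge\delta\}$.

\begin{defn}
Let $u$ be bounded and upper semicontinuous, and let $\theta=(t,\om)$ with $t<T$. We write $(\alpha,\beta,\gamma)\in\underline{\mathcal J}u(\theta)$ if, for some $\delta>0$,
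\[
\E^\P\big[u^\theta_\tau-\alpha\tau-\beta\cdot B_\tau-\tfrac12\gamma B_\tau\cdot B_\tau\big]\le u(\theta)
\]
for all $\P\in\cP$ and all stopping times $\tau\le H_\delta$. The function $u$ is a \emph{subsolution} if $-\alpha-G(\theta,u(\theta),\beta,\gamma)\le0$ for all such $\theta$ and $(\alpha,\beta,\gamma)$. A function $v$ is a \emph{supersolution} if $-v$ is a subsolution for the nonlinearity $-G(\theta,-y,-z,-\gamma)$. A \emph{$\cP$-viscosity solution} is both.
\end{defn}

\subsection{Main results}

A scheme is a family of real functionals $\T^\theta_h$, defined on a class of bounded functions on $\R^d$ that contains $C_b^\infty$. We assume that the recursion
\[
u^h(T,\cdot):=\xi,\qquad u^h(\theta):=\T_h^\theta[\psi_\theta],\qquad \psi_\theta(x):=u^h(t_{k+1},\om\oplus_kx),\quad\theta=(t_k,\om),
\]
is well defined. The truncation error is
\[
\cR_h(\theta,\f):=\frac{\T_h^\theta[\f]-\f(0)}h-G\big(\theta,\f(0),D\f(0),D^2\f(0)\big).
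\]

\begin{assum}\label{as:T}
(i) Consistency: $\cR_h(\theta,\f)\to0$ as $h\to0$, uniformly for $\theta$ in bounded sets and $\f$ in bounded subsets of $C_b^\infty$.

(ii) Monotonicity: $\f\le\psi$ implies $\T_h^\theta[\f]\le\T_h^\theta[\psi]+h\bar\delta(h)$, where $\bar\delta(h)\to0$.

(iii) Stability: $u^h$ is bounded uniformly in $h$.
\end{assum}

\begin{thm}\label{thm:cv}
Under Assumptions \ref{as:G} and \ref{as:T}, equation \eqref{ppde} has a unique bounded $\cP$-viscosity solution $u$. It is continuous, and $u^h\to u$ uniformly on compact sets.
\end{thm}

The comparison principle needed for this is the following.

\begin{prop}\label{prop:comp}
Under Assumption \ref{as:G}, let $u$ be a subsolution and $v$ a supersolution with $u(T,\cdot)\le v(T,\cdot)$. Then $u\le v$.
\end{prop}

We now turn to the error estimate. Here $h$ is fixed, and a number $\e$ measures the resolution of the scheme.

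\begin{assum}\label{as:B}
(i) For an arbitrary nonempty set $A$,
\[
G(\theta,y,z,\gamma)=\sup_{a\in A}\Big\{\tfrac12\sigma\sigma^\top(\theta,a):\gamma+b(\theta,a)\cdot z+c(\theta,a)y+f(\theta,a)\Big\}.
\]
The functions $\sigma,b,c,f,\xi$ are bounded by $C_0$ and are $C_0$-Lipschitz with respect to $|t-s|^{1/2}+\|\om^t-\tilde\om^s\|$, and $L\ge C_0\vee C_0^2$.

(ii) For some $\e\in[h^{1/4},1]$, the scheme is monotone with $\bar\delta(h)\le C_0\e$, and
\begin{equation}\label{res}
|\cR_h(\theta,\f)|\le C_0\Big(\e+\sum_{j=1}^4\e^j\|D^j\f\|_\infty\Big)\qquad\text{for all }\theta\text{ and all }\f\in C_b^\infty .
\end{equation}
\end{assum}

\begin{thm}\label{thm:rate}
Under Assumption \ref{as:B}, there is a constant $C=C(C_0,T,d)$ such that
\[
-C\e\log^{3/4}(1/h)\ \le\ u^h-u\ \le\ C\e\qquad\text{on }\Theta_h .
\]
If Assumption \ref{as:B}\,(i) holds with $\|\cdot\|_2$ in place of $\|\cdot\|$, and in particular for PDEs, then
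\[
|u^h-u|\le C\e\qquad\text{on }\Theta_h.
\]
\end{thm}

Example \ref{eg:sharp} shows that the order $\e$ cannot be improved on either side.

\begin{rem}[Comparison with Ren and Tan \cite{RT}]
Our monotonicity and stability conditions are weaker than theirs, and we do not assume comparison. In return, $G$ is Lipschitz in $(y,z,\gamma)$, and consistency is uniform on bounded sets instead of pointwise. The two sets of hypotheses are therefore not nested. Example \ref{eg:point} shows that pointwise consistency is insufficient under ordinary monotonicity. Assumption \ref{as:G}\,(ii) is used only in Proposition \ref{prop:comp}. It can be dropped if, as in \cite{RT}, one assumes uniform equicontinuity of $(u^h)$ and comparison for uniformly continuous solutions.
\end{rem}

\begin{rem}[Earlier comparison principles]
Ren, Touzi and Zhang \cite{RTZ} treat solutions that are uniformly continuous in an $L^p$ norm, and Ren \cite{Ren} treats semicontinuous solutions of semilinear equations. The closest result is that of Tang and Zhou \cite{TZ}, for a Crandall--Lions notion of solution. We borrow the gauge function of Zhou \cite{Zhou} used there, and the idea of working on compact sets of paths from Lukoyanov \cite{Luk}. What we need is that Proposition \ref{prop:comp} requires only boundedness and semicontinuity.
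\end{rem}

\begin{rem}[Comparison with Barles and Jakobsen \cite{BJ}]
For PDEs, let $E(r)$ be the truncation error on functions whose $j$-th derivatives are of size $r^{1-j}$. The two bounds of \cite{BJ} are $\min_r(r+E(r))$ and $\min_r(r^{1/3}+E(r))$. Under \eqref{res} they are of order $\e$ and, in general, $\e^{2/5}$. Theorem \ref{thm:rate} gives $\e$ on both sides. The framework of \cite{BJ} also contains implicit schemes, which we do not discuss.
\end{rem}

\section{Examples of monotone schemes}\label{sec:ex}

Stability of the schemes below follows from monotonicity, by comparison with constants.

\subsection{Finite difference schemes}

For $d=1$, the scheme of \cite{RT} is
\[
\T^\theta_h[\psi]=\psi(0)+hG\Big(\theta,\psi(0),\frac{\psi(\Delta x)-\psi(0)}{\Delta x},\frac{\psi(\Delta x)-2\psi(0)+\psi(-\Delta x)}{\Delta x^2}\Big).
\]
It is monotone under the conditions given there, and Taylor's formula gives
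$|\cR_h|\le C(\Delta x\|D^2\f\|_\infty+\Delta x^2\|D^4\f\|_\infty)$.
The explicit upwind schemes of \cite{KD}, which allow degeneracy and $d>1$, satisfy the same bound. Thus Theorem \ref{thm:cv} applies, and \eqref{res} holds with $\e=h^{1/4}\vee\Delta x^{1/2}$. For Bellman PDEs and $h\asymp\Delta x^2$, the error is $O(\Delta x^{1/2})$, compared with $O(\Delta x^{1/5})$ in \cite{BJ}.

\subsection{Semi-Lagrangian schemes}

Let $\varsigma$ be a centered random vector with identity covariance and $\E|\varsigma|^3<\infty$. For $C_0h\le1$, set
\begin{equation}\label{SL}
\T_h^\theta[\psi]=\sup_{a\in A}\Big\{(1+hc)\,\E\psi\big(hb+\sqrt h\,\sigma\varsigma\big)+hf\Big\}(\theta,a).
\end{equation}
This scheme is monotone, and \eqref{res} holds with $\e=h^{1/6}$. If $\E\varsigma^{\otimes3}=0$ and $\E|\varsigma|^4<\infty$, then $|\cR_h|\le Ch\sum_{j=1}^4\|D^j\f\|_\infty$, so we may take $\e=h^{1/4}$. The corresponding inf--sup scheme is covered by Theorem \ref{thm:cv}.

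\subsection{Two counterexamples}

\begin{eg}[The order $\e$ is attained]\label{eg:sharp}
Take $d=1$, $G=z$ and $\xi=\pm(1\wedge|\om_T-T|)$, so that $u(0,0)=0$. The classical upwind scheme $\T_h[\psi]=\psi(0)+h\e^{-2}(\psi(\e^2)-\psi(0))$ satisfies Assumption \ref{as:B}. Here $u^h(0,0)=\pm\E[1\wedge|\e^2N-T|]$, where $N$ is binomial with parameters $(n,h\e^{-2})$. By the central limit theorem, $u^h(0,0)\sim\pm\sqrt{2T/\pi}\,\e$ as $\e\to0$.
\end{eg}

\begin{eg}[Pointwise consistency is not enough]\label{eg:point}
Take $d=1$, $G=0$ and $\xi=1\wedge\|\om\|$, so that $u(0,0)=0$. For $\theta=(t_k,\om)$, let $\rho:=1\wedge\big(h\vee\max_{j<k}|\om_{t_{j+1}}-\om_{t_j}|\big)$ and
\[
\T^\theta_h[\psi]:=\psi(0)+h\rho^{-1/2}\big(\psi(2\rho)-\psi(0)\big).
\]
The scheme is monotone and stable, and $|\cR_h|\le2\sqrt\rho\,\|\f'\|_\infty$. This tends to $0$ along every convergent sequence $\theta_h\to\theta$, since the limiting path is uniformly continuous.

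However, $u^h(0,0)=\E\xi(X)$ for a chain $X$ that makes successive jumps $2h,4h,\dots$ after mean waiting times $\sqrt h,\sqrt{2h},\dots$. Let $r:=1\wedge(T/8)^2$ and $h<r$. The mean time until a jump of size at least $r$ is at most $4\sqrt r\le T/2$. Hence $u^h(0,0)\ge r/2$, and the scheme does not converge to $u$.
\end{eg}

\section{Proofs}\label{sec:proofs}

\subsection{Preliminary results}

We use the minimax theorem in the following form. If $E\subset\R\times\R^p$ is bounded and nonempty, and $R>0$, then
\begin{equation}\label{minimax}
\min_{|\lambda|\le R}\ \sup_{(s,v)\in E}(s-\lambda\cdot v)=\sup_{(s,v)\in\mathrm{conv}E}(s-R|v|).
\end{equation}
Let $\chi(x):=x(1+|x|^4)^{-1/4}$, and let $\phi$ be the vector of all monomials of degrees $1$ to $4$ in the coordinates of $\chi$. Its components lie in $C_b^\infty$ and vanish at $0$. The operator $\cL^{b,\Sigma}$ maps $\chi_i$ to $b_i$, $\chi_i\chi_j$ to $\Sigma_{ij}$, and the other monomials to $0$. We write $\E_k$ for the conditional expectation at step $k$.

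\begin{lem}\label{lem:tight}
For a sequence $h\to0$, let $X=X^h$ be adapted sequences with $X_0=0$, and let $(b_k,\Sigma_k)\in\cK$ be adapted. Put $e_k:=\E_k\phi(\Delta X_k)-h\cL^{b_k,\Sigma_k}\phi$. If $\E\sum_k|e_k|\to0$, then the laws of $X$ are tight on $\Omega$ and their limit points belong to $\cP$.
\end{lem}

\begin{proof}
We may freeze $X$ once $\sum|e_k|$ exceeds $1$, an event of vanishing probability. Since $\E\sum|\chi(\Delta X_k)|^4\to0$, both $\max|\Delta X_k|$ and $\sum|\Delta X_k-\chi(\Delta X_k)|$ tend to $0$ in probability. Hence $X=h\sum b_k+M+o(1)$ uniformly in probability, where $M:=\sum(\chi(\Delta X_k)-\E_k\chi(\Delta X_k))$.

The martingale $M$ has bounded jumps whose maximum tends to $0$ in probability. Its predictable covariation is bounded and equals $h\sum\Sigma_k+o(1)$ in $L^1$, so all its moments are bounded. The triple $(h\sum b_k,h\sum\Sigma_k,M)$ is therefore tight with continuous limits \cite[Chapter VI]{JS}. In any limit, the third component is a martingale whose covariation is the second, and the derivative of the first two lies in the closed convex set $\cK$. Projecting on the filtration of the limit of $X$ preserves this constraint.
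\end{proof}

Let $\mathcal D_m$ be the partition of $[0,T]$ into $2^m$ equal intervals, and let $\Delta_I$ denote the increment over $I$. With $K:=L^2+(d+2)L$, set
\[
\Psi(t,\om):=e^{-2t}\sum_{m\ge0}2^{m/2}\sum_{I\in\mathcal D_m}\big(|\Delta_I\om^t|^2+K|I\cap[t,T]|\big)^2 .
\]

\begin{lem}\label{lem:Psi}
The function $\Psi$ is lower semicontinuous and $\Psi(0,0)<\infty$. Its sublevel sets are compact, and on each of them the paths $\om^t$ are uniformly $\frac18$-H\"older. Moreover, $\E^\P[\Psi^\theta_\tau]\le\Psi(\theta)$ for all $\P\in\cP$ and all stopping times $\tau\le T-t$.
\end{lem}

\begin{proof}
Each term is continuous, and $\Psi(0,0)=K^2T^2\sum2^{-m/2}$. A bound on $\Psi$ gives $|\Delta_I\om^t|\le C2^{-m/8}$, and dyadic chaining gives the H\"older bound. Finally, let $x:=\Delta_IB^t$ and $V:=|x|^2+K|I\cap[t,T]|$. The process $V$ is constant outside $I$. On $I$, the drift of $V^2$ is
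$2V(2x\cdot b+\mathrm{Tr}\,\Sigma-K)+4\Sigma x\cdot x\le2V^2$.
So each $e^{-2t}V^2$ is a supermartingale, whatever the starting point.
\end{proof}

\subsection{Proof of Proposition \ref{prop:comp}}

Suppose that $u>v$ at some point. After a shift, we may assume that this point is $(0,0)$. For small $\eta>0$, the maximum
\[
m(\eta):=\max_\Theta\ e^{2Lt}(u-v-2\eta\Psi)
\]
is positive, and it is bounded uniformly in $\eta$. We shall prove that $m(\eta/2)\ge\frac32m(\eta)$, which is absurd.

\medskip\noindent{\bf 1.} Following \cite{Zhou}, let $\Upsilon(M,x):=M^{-4}\big((M^2-|x|^2)^+\big)^3+3|x|^2$, with $\Upsilon(0,x):=3|x|^2$. This function is continuous, and $C^2$ in $x$. It satisfies
\[
\Upsilon(M,x)=\Upsilon(M\vee|x|,x)\ge(M\vee|x|)^2,\qquad|D_x\Upsilon|\le6|x|,\qquad|D_x^2\Upsilon|\le C .
\]
For $\kappa\ge1$, choose a finite partition $\pi$ of $[0,T]$ with mesh at most $\kappa^{-8}$. The function $\Upsilon_\kappa(t,\om):=\Upsilon(\max_{s\in\pi,s\le t}|\om_s|,\om_t)$ is continuous. By Lemma \ref{lem:Psi},
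\[
m_\kappa:=\max_{t,\om,\om'}\ e^{2Lt}\big\{(u-\eta\Psi)(t,\om)-(v+\eta\Psi)(t,\om')-\kappa\Upsilon_\kappa(t,\om-\om')\big\}\ \ge\ m(\eta)
\]
is attained at points $\hat\theta=(\hat t,\hat\om)$ and $\hat\theta'=(\hat t,\hat\om')$ of a sublevel set of $\Psi$ that does not depend on $\kappa$. Hence $r:=\|(\hat\om-\hat\om')^{\hat t}\|\le\Upsilon_\kappa^{1/2}+C_\eta/\kappa$, and $r\to0$ as $\kappa\to\infty$. Along a subsequence, $\hat\theta$ and $\hat\theta'$ tend to the same point $\theta_\eta=(t_\eta,\om_\eta)$. By semicontinuity, $\theta_\eta$ attains $m(\eta)$, $m_\kappa\to m(\eta)$, and $\kappa\Upsilon_\kappa\to0$. In particular $t_\eta<T$ and $\kappa r^2\to0$.

\medskip\noindent{\bf 2.} Fix a large $\kappa$. Let $t^+$ be the first point of $\pi$ strictly after $\hat t$, and let $M:=\max_{s\in\pi,s\le\hat t}|\hat\om_s-\hat\om'_s|$. For $t<t^+$ and a large constant $R$, define
\begin{align*}
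U(t,x)&:=(-R)\vee\sup\{(u-\eta\Psi)(t,\om):\ \om^{\hat t}=\hat\om^{\hat t},\ \om_t=x\},\\
V(t,x)&:=R\wedge\inf\{(v+\eta\Psi)(t,\om):\ \om^{\hat t}=(\hat\om')^{\hat t},\ \om_t=x\},
\end{align*}
with $U:=-R$ and $V:=R$ for $t<\hat t$. By compactness, $U$ and $-V$ are upper semicontinuous, and the extrema are attained wherever the truncation is inactive. The function
\[
U(t,x)-V(t,x')-\kappa\Upsilon(M,x-x')-m_\kappa e^{-2Lt}
\]
has its maximum at $(\hat t,\hat\om_{\hat t},\hat\om'_{\hat t})$.

Let $(\alpha,\beta,\gamma)$ be a classical parabolic superjet of $U$ at $(t,x)$. If $U(t,x)=-R$, then $\alpha=0$. Otherwise, let $\theta=(t,\om)$ attain $U(t,x)$. For small $\delta$ and $\tau\le H_\delta$, we have $(u-\eta\Psi)^\theta_\tau\le U(t+\tau,x+B_\tau)$. Taking expectations and using Lemma \ref{lem:Psi}, we find $(\alpha+\iota,\beta,\gamma+\iota I)\in\underline{\mathcal J}u(\theta)$ for every $\iota>0$. Hence
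\begin{equation}\label{jet}
-\alpha\le G(\theta,u(\theta),\beta,\gamma).
\end{equation}
This inequality extends to limiting superjets at $(\hat t,\hat\om_{\hat t})$, with $\theta=\hat\theta$. Indeed, the maximizers $\theta$ are equicontinuous continuations of $\hat\theta$, so they tend to $\hat\theta$. The values of $u-\eta\Psi$ converge, and both terms are upper semicontinuous, so $u(\theta)\to u(\hat\theta)$. The symmetric statements hold for $V$.

\medskip\noindent{\bf 3.} By \eqref{jet}, the time components of the semijets are bounded on one side when the other components are bounded. This is the hypothesis of the parabolic theorem of sums \cite[Theorem 8.3]{CIL}, with time reversed. That theorem gives a limiting superjet $(\alpha,\beta,\gamma)$ of $U$ and a limiting subjet $(\alpha',\beta,\gamma')$ of $V$ at the maximum point, with
\[
\alpha'-\alpha=2Lm_\kappa e^{-2L\hat t},\qquad|\beta|\le6\kappa r,\qquad\gamma x\cdot x-\gamma'x'\cdot x'\le C\kappa|x-x'|^2 .
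\]
By \eqref{jet} and Assumption \ref{as:G},
\[
2Lm_\kappa e^{-2L\hat t}\le L\big(u(\hat\theta)-v(\hat\theta')\big)+\rho(C\kappa r^2+r).
\]
Letting $\kappa\to\infty$ gives $2m(\eta)\le e^{2Lt_\eta}(u-v)(\theta_\eta)=m(\eta)+2\eta e^{2Lt_\eta}\Psi(\theta_\eta)$. Therefore $m(\eta/2)\ge m(\eta)+\eta e^{2Lt_\eta}\Psi(\theta_\eta)\ge\frac32m(\eta)$. \qed

\subsection{Proof of Theorem \ref{thm:cv}}

Let $\overline u(\theta)$ and $\underline u(\theta)$ be the upper and lower limits of $u^h(\theta')$ as $h\to0$ and $\Theta_h\ni\theta'\to\theta$. We show that $\overline u$ is a subsolution with $\overline u(T,\cdot)\le\xi$. By symmetry, $\underline u$ is a supersolution with $\underline u(T,\cdot)\ge\xi$. Proposition \ref{prop:comp} then gives $\overline u=\underline u$, and the theorem follows.

Fix $\theta_0$, steps $h=h_i\to0$, and grid points $\theta_i=(s_i,\om_i)\to\theta_0$ with $u^h(\theta_i)\to\overline u(\theta_0)$. For a sequence $X$ starting at $0$, write $\theta_i^k:=(s_i+kh,\om_i\otimes_{s_i}X)$. Put $\cG_\lambda:=\max_{\cK}\lambda\cdot\cL^{b,\Sigma}\phi$.

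\medskip\noindent{\bf 1.} Suppose that $(\alpha,\beta,\gamma)\in\underline{\mathcal J}\overline u(\theta_0)$ and $\alpha+G(\theta_0,\overline u(\theta_0),\beta,\gamma)=-5\kappa<0$. Choose $p\in C_b^\infty$ equal to $\overline u(\theta_0)+\beta\cdot x+\frac12\gamma x\cdot x$ on the unit ball, and set
\[
w_k:=u^h(\theta_i^k)-\alpha kh-p(X_k).
\]
Fix $\delta>0$ small. For large $i$, as long as $kh\le\delta$ and $\max_{j\le k}|X_j|<\delta$, we have
\begin{equation}\label{local}
2Lw_k\le\kappa,\qquad\alpha+G\big(\theta_i^k,\alpha kh+p(X_k),Dp(X_k),D^2p(X_k)\big)\le-4\kappa .
\end{equation}
Let $\psi(x)$ be the value of $w_{k+1}$ when $\Delta X_k=x$. We claim that, for each $R$ and all large $i$, uniformly over these positions,
\begin{equation}\label{claim}
\sup_x(\psi-\lambda\cdot\phi)(x)>y:=(1+Lh)w_k+2\kappa h-h\cG_\lambda\qquad\text{for all }|\lambda|\le R .
\end{equation}
Otherwise $\psi_{\theta_i^k}\le\alpha(k+1)h+p(X_k+\cdot)+y+\lambda\cdot\phi$, and the right-hand side ranges over a bounded subset of $C_b^\infty$. Monotonicity, consistency, Assumption \ref{as:G}\,(i) and \eqref{local} would then give
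\[
w_k\le y+h\big(-4\kappa+L|w_k|+\cG_\lambda\big)+o(h)\le w_k-\kappa h+o(h),
\]
which is impossible.

Apply \eqref{minimax} to the set of pairs $(\psi(x),\phi(x)-h\cL^{b,\Sigma}\phi)$, where $x\in\R^d$ and $(b,\Sigma)\in\cK$. By \eqref{claim}, there are a finitely supported probability $\mu$ and $(b,\Sigma)\in\cK$ such that
\begin{equation}\label{onestep}
\mu(\psi)-R\,|\mu(\phi)-h\cL^{b,\Sigma}\phi|\ \ge\ (1+Lh)w_k+\kappa h .
\end{equation}
By a diagonal argument, we may take $R=R_i\to\infty$.

\medskip\noindent{\bf 2.} As in \cite{RT}, we localize with a deterministic time $s<\delta$. Run the chain $X$ with the transitions \eqref{onestep} until the first step $\nu$ at which $\nu h\ge s$ or $|X_\nu|\ge\delta$, and freeze it afterwards. In the notation of Lemma \ref{lem:tight},
\[
\E\big[(1+Lh)^{-\nu}w_\nu\big]\ge w_0+e^{-LT}\,\E\sum_{k<\nu}\big(\kappa h+R_i|e_k|\big).
\]
Since $w$ is bounded, the lemma applies. Along a subsequence, the law of $X$ tends to some $\P\in\cP$ under which $B$ is constant after $s$. We have $w_0\to0$, and $\nu=\lceil s/h\rceil$ outside the closed event $\{\|X\|\ge\delta\}$. Skorokhod's representation and Fatou's lemma give
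\[
e^{-Ls}\,\E^\P\big[\overline u^{\theta_0}_s-\alpha s-p(B_s)\big]+C\,\P(\|B\|\ge\delta)\ \ge\ \kappa e^{-LT}s ,
\]
with $C$ independent of $s$. The jet inequality with $\tau=s\wedge H_\delta$ bounds the expectation above by $C\,\P(\|B\|\ge\delta)$. This probability is at most $C_\delta s^2$, by a fourth moment estimate. For small $s$ we obtain a contradiction, so $\overline u$ is a subsolution.

\medskip\noindent{\bf 3.} Let $\theta_0=(T,\om)$ and $C_1>\sup|G(\cdot,0,0,0)|+L\sup|u^h|$. Repeat Step 1 with $\alpha=0$, $p=0$ and $y:=w_k-C_1h-h\cG_\lambda$. As long as $\max_{j\le k}|X_j|<1$, this gives \eqref{onestep} with right-hand side $w_k-C_1h$. Run the chain until it leaves the unit ball or $s_i+kh=T$. Lemma \ref{lem:tight} applies again, and $T-s_i\to0$, so $\|X\|\to0$ in probability. Hence $\overline u(T,\om)\le\lim\E\,\xi(\om_i\otimes_{s_i}X)=\xi(\om)$. \qed

\subsection{A coupling result}

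From now on, $C$ depends only on $(C_0,T,d)$. We assume that $h\le\e^4$ and that $\e$ is smaller than a constant depending on $(C_0,T,d)$, and we put $\ell:=\log(1/h)$. For a covariance matrix $\Sigma$ with $|\Sigma|\le C$, we call a random vector $\eta$ a \emph{$\Sigma$-increment} if
\[
\E\eta=0,\quad|\eta|\le C\e,\quad|\E\eta^{\otimes2}-h\Sigma|\le Ch\e^2,\quad|\E\eta^{\otimes3}|\le Ch\e^3,\quad\E|\eta|^4\le Ch\e^4 .
\]
Let $\gamma\sim N(0,h\Sigma)$, and suppose that $|D^rJ(x)|\le\Lambda\e^{-r}(1+|x|^2/\e^2)$ for $r=2,3,4$. Taylor's formula gives
\begin{equation}\label{taylor}
|\E J(z+\eta)-\E J(z+\gamma)|\le C\Lambda h\,(1+|z|^2/\e^2).
\end{equation}

A Borel functional of $(t,w)\in[0,T]\times C([0,T];\R^m)$ is \emph{simple} if, on each cell $[s,s')$ of some finite partition, it is a function of $w|_{[0,s]}$ alone. Fix a simple $d\times m$ matrix functional $\mathbf S$ with $|\mathbf S|\le C_0$. Given a path $W$, write
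\[
S_t:=\mathbf S(t,W),\qquad\bar\Sigma_k:=\frac1h\int_{t_k}^{t_{k+1}}S_tS_t^\top dt .
\]
A \emph{device} receives $W$ progressively. At each time $t_{k+1}$ it draws an output, from a law that depends measurably on $W|_{[0,t_{k+1}]}$ and on its earlier outputs. The output includes a vector $\Delta N_k$, which under this law is a $\bar\Sigma_k$-increment.

\begin{prop}\label{prop:track}
Every device can be fed with a process $W$ that is a Brownian motion in its own filtration, in such a way that $N_k:=\sum_{j<k}\Delta N_j$ and $M_k:=\int_0^{t_k}S\,dW$ satisfy
\[
\max_k\E|N_k-M_k|^2\le C\e^2,\qquad\E\max_k|N_k-M_k|\le C\e\ell^{3/4}.
\]
\end{prop}

\begin{proof}
{\bf 1. Construction.} Let $\widetilde W$ be a Brownian motion in $\R^m$ and let $Z_0\sim N(0,\e^2I)$. They are independent of each other and of the random draws used by the device. On $[t_k,t_{k+1})$, put $P_t:=\e^2I-\int_{t_k}^tSS^\top ds\ge\frac12\e^2I$. Define the observation $O$, with $O_0=0$, and the hidden process $Z$ by
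\begin{equation}\label{system}
\begin{gathered}
dO=S^\top P^{-1}Z\,dt+d\widetilde W,\qquad dZ=-S\,dO\quad\text{on }(t_k,t_{k+1}),\\
Z_{t_{k+1}}=Z_{t_{k+1}-}+\Delta N_k .
\end{gathered}
\end{equation}
Let $(\cF^O_t)$ be the filtration of $O$, and set
\[
\hat Z_t:=\E[Z_t|\cF^O_t],\qquad\hat H:=S^\top P^{-1}\hat Z,\qquad W:=O-\int_0^\cdot\hat H\,dt .
\]
These definitions are not circular. Refine the partition of $\mathbf S$ so that it contains the grid. On each cell, $S$ is determined by the earlier values of $W$, and \eqref{system} is a linear equation. This defines $(O,Z)$ on the cell, and then $W$. Choosing Borel versions, we see by induction that $S$ is a simple functional of $O$ bounded by $C_0$. For fixed $h$, the processes $O$, $Z$ and $\hat H$ have finite moments of all orders.

By the innovation theorem \cite{LS}, $W$ is an $\cF^O$-Brownian motion. Moreover,
\begin{equation}\label{NM}
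N_k-M_k=Z_{t_k}-Z_0+\sA_{t_k},\qquad\sA_t:=\int_0^tS\hat H\,ds .
\end{equation}
Between grid times, $d(P^{-1}Z)=-P^{-1}S\,d\widetilde W$. Hence
\begin{equation}\label{instep}
\E|Z_t|^2\le2\E|Z_{t_k}|^2+Ch\qquad\text{for }t_k\le t<t_{k+1}.
\end{equation}

\medskip\noindent{\bf 2. The Gaussian model.} Keep the functional $S$ of $O$ obtained in Step 1. The \emph{model} is the system \eqref{system} with $\Delta N_j$ replaced by $(h\bar\Sigma_j)^{1/2}g_j$, where the $g_j$ are independent standard Gaussian vectors. Fix $k$ and the past of $O$ up to $t_k$. Let $\P^{k,z}$ be the law of the model restarted from $Z_{t_k}=z$, and let $\Q^{k,z}$ be its law when $Z_{t_k}\sim N(z,\e^2I)$.

Put $\Gamma_k:=I$ and $\Gamma_{j+1}:=(I-\e^{-2}h\bar\Sigma_j)\Gamma_j$. These matrices are contractions. Summing the differences $|\Gamma_jx|^2-|\Gamma_{j+1}x|^2$ gives
\begin{equation}\label{diss}
\sum_{j\ge k}h\,\bar\Sigma_j\Gamma_jx\cdot\Gamma_jx\le\e^2|x|^2 .
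\end{equation}

Under $\Q^{k,z}$, the Kalman--Bucy filter \cite{LS} applies on each cell. The conditional covariance $\Pi$ of $Z$ solves $\dot\Pi=-\Pi P^{-1}SS^\top P^{-1}\Pi$, so $\Pi=P$. The Gaussian jump at $t_{j+1}$ restores it to $\e^2I$. The conditional mean $\mu$ solves $\dot\mu=-SS^\top P^{-1}\mu$, so $P^{-1}\mu$ is constant between grid times. Consequently, under $\Q^{k,z}$,
\begin{equation}\label{kalman}
Z_{t_j}\mid\cF^O_{t_j}\sim N(\Gamma_jz,\e^2I),\qquad dO=H^zdt+dW^z,\qquad\int_{t_k}^T|H^z|^2dt\le\frac{|z|^2}{\e^2}.
\end{equation}
Here $W^z$ is a Brownian motion and $H^z=\e^{-2}S^\top\Gamma_jz$ on $[t_j,t_{j+1})$. The last bound is \eqref{diss}.

We next shift the starting point without changing $O$. Under $\P^{k,z}$, replace $Z$ by $Z+\Gamma_jx$ on $[t_j,t_{j+1})$, and $Z_T$ by $Z_T+\Gamma_nx$. The result, denoted by $Z+\Gamma x$, solves \eqref{system} with the same $O$ and with the noises
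\[
\widetilde W-\int S^\top P^{-1}\Gamma x\,dt\qquad\text{and}\qquad g_j-\e^{-2}(h\bar\Sigma_j)^{1/2}\Gamma_jx .
\]
By Girsanov's theorem,
\begin{equation}\label{shift}
\E^{k,z+x}F(O,Z)=\E^{k,z}\big[F(O,Z+\Gamma x)\,\sL(x)\big],\qquad\sL(x)=e^{\Xi\cdot x-\frac12Qx\cdot x},
\end{equation}
where $\E^{k,z}\sL(x)=1$ and $Qx\cdot x$ is the total squared size of the two shifts. We have
\[
\int_{t_j}^{t_{j+1}}P^{-1}SS^\top P^{-1}dt=(\e^2I-h\bar\Sigma_j)^{-1}-\e^{-2}I\le2\e^{-4}h\bar\Sigma_j ,
\]
so \eqref{diss} gives $0\le Q\le3\e^{-2}I$. Thus $\e\,\Xi$ is sub-Gaussian, uniformly in $z$. In particular,
\begin{equation}\label{score}
\|\sL(x)\|_{L^2}\le C\ \text{ for }|x|\le\e,\qquad\|D^r\sL(0)\|_{L^2}\le C\e^{-r}\ \text{ for }r\le4 .
\end{equation}

Now use \eqref{shift} to pass from $z+x$ back to $z$, apply the Cauchy--Schwarz inequality, and average over $x\sim N(0,\e^2I)$ conditioned on $|x|\le\e$. For $p\ge1$, this gives
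\begin{equation}\label{point}
\|F(O,Z)\|_{L^p(\P^{k,z})}\le C\,\Big\|\sup_{|x|\le\e}|F(O,Z+\Gamma x)|\Big\|_{L^{2p}(\Q^{k,z})}.
\end{equation}
Together with \eqref{kalman}, it yields
\begin{equation}\label{moments}
\|Z_{t_j}\|_{L^4(\P^{k,z})}\le C(|z|+\e),\qquad\Big\|\max_{j\ge k}|Z_{t_j}|\Big\|_{L^2(\P^{k,z})}\le C(|z|+\e\sqrt\ell).
\end{equation}

\medskip\noindent{\bf 3. Replacement.} Let $F$ be a function of $O|_{[0,t_j]}$ and of $Z_{t_0},\dots,Z_{t_j}$, smooth with polynomially growing derivatives in the latter variables. For $1\le k\le j$, fix the past of $O$ up to $t_k$ and the values $Z_{t_0},\dots,Z_{t_{k-1}}$. Suppose that there is a number $F_k$, depending only on this past, such that for all $z$
\begin{equation}\label{hyp}
\Big\|D_x^r\big|_{x=0}\big(F(O,Z+\Gamma x)-F_k\big)\Big\|_{L^2(\P^{k,z})}\le\Lambda\e^{-r}\Big(1+\frac{|z|^2}{\e^2}\Big),\qquad r=0,\dots,4 .
\end{equation}
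With $\E$ denoting expectation in the system of Step 1, we claim that
\begin{equation}\label{lindeberg}
\E F\le\E^{\Q^{0,0}}F+C\Lambda h\sum_{k<j}\big(1+\e^{-2}\,\E|Z_{t_k}|^2\big).
\end{equation}

Indeed, by \eqref{shift}, \eqref{score} and Leibniz's rule, the function $J(z):=\E^{k,z}F$ satisfies $|D^rJ(z)|\le C\Lambda\e^{-r}(1+|z|^2/\e^2)$ for $1\le r\le4$. Consider the hybrid systems that use the device for the first $k$ jumps and Gaussian jumps afterwards. Two consecutive hybrids agree before $t_k$, differ in the law of the jump at $t_k$, and then both follow the model. Conditionally on the past, \eqref{taylor} with $z=Z_{t_k-}$ bounds the difference between their expectations of $F$. Summing over $k$ and using \eqref{instep} proves \eqref{lindeberg}.

\medskip\noindent{\bf 4. Three choices of $F$.} First take $F=|Z_{t_j}|^2$ and $F_k=0$. By \eqref{moments}, condition \eqref{hyp} holds with $\Lambda=C\e^2$. Then \eqref{lindeberg}, Gronwall's lemma and \eqref{instep} give
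\begin{equation}\label{Z2}
\sup_{t\le T}\E|Z_t|^2\le C\e^2 .
\end{equation}
From now on, the last term in \eqref{lindeberg} is therefore at most $C\Lambda$.

Second, let $H$ be a bounded simple functional of $O$. Put
\[
\mathsf F_t:=\int_0^tH\cdot dO-\frac12\int_0^t|H|^2ds,\qquad F:=\max_{t\le T}\mathsf F_t,\qquad F_k:=\max_{t\le t_k}\mathsf F_t .
\]
Under $\Q^{k,z}$, \eqref{kalman} gives
\[
0\le F-F_k\le\frac{|z|^2}{\e^2}+\max_{t\ge t_k}\Big(\int_{t_k}^tH\cdot dW^z-\frac14\int_{t_k}^t|H|^2ds\Big).
\]
The last maximum exceeds $x$ with probability at most $e^{-x/2}$. By \eqref{point}, condition \eqref{hyp} holds with $\Lambda=C$, whatever $H$ is. Also $\E^{\Q^{0,0}}F\le C$. Hence
\[
\E\int_0^T\big(H\cdot\hat H-\tfrac12|H|^2\big)dt=\E\mathsf F_T\le C.
\]
Letting $H\to\hat H$ in $L^2$, we obtain the entropy bound
\begin{equation}\label{entropy}
\E\int_0^T|\hat H|^2dt\le C .
\end{equation}

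Third, let $\lambda:=\ell^{1/4}/\e$ and $F:=\lambda^{-1}\log\sum_{j\le n}\sum_{i\le d}2\cosh(\lambda Z^i_{t_j})$. Let $F_k$ be the same expression with $j<k$. Then $0\le F-F_k\le\max_{j\ge k}|Z_{t_j}|+C\ell/\lambda$, and the derivatives of order $r\ge1$ in \eqref{hyp} are bounded by $C\lambda^{r-1}$. By \eqref{moments}, condition \eqref{hyp} holds with $\Lambda=C\e\ell^{3/4}$. By \eqref{kalman}, $\E^{\Q^{0,0}}F\le C\e\ell^{3/4}$. Thus
\begin{equation}\label{Zmax}
\E\max_j|Z_{t_j}|\le C\e\ell^{3/4}.
\end{equation}

\medskip\noindent{\bf 5. The drift.} The process $Z+\int SS^\top P^{-1}Z\,dt$ is a martingale in the full filtration. Its projection shows that $\sM:=\hat Z+\sA$ is an $\cF^O$-martingale. Integration by parts gives
\begin{equation}\label{ibp}
|\hat Z_t|^2=|\sM_t|^2-2\int_0^t\sA\cdot d\sM-2\int_0^t\hat Z\cdot S\hat H\,ds .
\end{equation}
Since $|P-\e^2I|\le Ch$, we have $|S^\top\hat Z-\e^2\hat H|\le C\e^2|\hat Z|$. By \eqref{Z2} and \eqref{entropy}, it follows that $\E\int_0^T|\hat Z\cdot S\hat H|\,dt\le C\e^2$.

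Taking expectations in \eqref{ibp} now gives $\E|\sM_T|^2\le C\e^2$. Next take the supremum in \eqref{ibp}, use $\sA=\sM-\hat Z$, and apply the Doob and Burkholder--Davis--Gundy inequalities. This gives
\[
\E\sup|\sA|^2\le C\e^2+C\e\,\big(\E\sup|\sA|^2\big)^{1/2},
\]
so $\E\sup|\sA|^2\le C\e^2$. The proposition follows from \eqref{NM}, \eqref{Z2} and \eqref{Zmax}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:rate}}

Comparison with constants gives $|u^h|\le C$. The solution $u$ is the limit of the scheme \eqref{SL} by Theorem \ref{thm:cv}, so also $|u|\le C$. We may therefore assume that $\e$ is small. The assumptions are preserved by a shift, so it suffices to work at $(0,0)$. Put $\e_*:=\e\ell^{3/4}$ in the general case, and $\e_*:=\e$ when the data are Lipschitz for $\|\cdot\|_2$.

\medskip\noindent{\bf 1. The control problem.} Extend $b,c,f$ and $\Sigma:=\sigma\sigma^\top$ linearly to finitely supported probabilities $q$ on $A$. If $q$ is supported in a finite set $A_0$, the block matrix $S(\theta,q):=(\sqrt{q(a)}\,\sigma(\theta,a))_{a\in A_0}$ satisfies $SS^\top=\Sigma(\theta,q)$. It has the same bound and Lipschitz constant as $\sigma$.

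A \emph{control} consists of a finite set $A_0$ and a simple functional $q_t$ of a Brownian motion $W$ in $\R^{d|A_0|}$, with values in the probabilities on $A_0$. Let $dX^q=b(t,X^q,q_t)dt+S(t,X^q,q_t)dW$ with $X_0^q=0$, and set
\[
\mathsf J(q):=\E\Big[e^{\int_0^Tc}\,\xi(X^q)+\int_0^Te^{\int_0^tc}f\,dt\Big],\qquad V:=\sup_q\mathsf J(q).
\]
By conditioning, $\mathsf J(q)\le V$ also when $q$ depends on additional randomness independent of $W$. We shall prove that
\begin{equation}\label{goal}
-C\e_*\le u^h(0,0)-V\le C\e .
\end{equation}
The number $V$ does not depend on $h$ or on the scheme. Applying \eqref{goal} to the scheme \eqref{SL} with Rademacher $\varsigma$ and letting $h\to0$, we get $V=u(0,0)$ by Theorem \ref{thm:cv}. So \eqref{goal} proves the theorem.

For sequences $(q_k)$ and $(y_k)$, define
\[
\Phi(q,y):=\Lambda_n\xi(y)+h\sum_{k<n}\Lambda_kf(t_k,y,q_k),\qquad\Lambda_k:=\prod_{j<k}\big(1+hc(t_j,y,q_j)\big).
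\]
We use the following form of Gronwall's lemma. If $0\le\sD_0\le\dots\le\sD_n\le1$ are random variables, then
\begin{equation}\label{gronwall}
\E\sD_k\le C\rho+C\,\E\Big(h\sum_{j<k}\sD_j^2\Big)^{1/2}\ \text{ for all }k\quad\Longrightarrow\quad\E\sD_n\le C'\rho .
\end{equation}
It follows from $(h\sum_{j<k}\sD_j^2)^{1/2}\le\sD_k/(2C)+Ch\sum_{j<k}\sD_j$. Recall also that $\E\sup|M|\le C\,\E\langle M\rangle^{1/2}$ for square integrable martingales starting at $0$, where $\langle M\rangle$ is the predictable variation.

Let $q$ be a control, possibly randomized, and put $\bar q_k:=h^{-1}\int_{t_k}^{t_{k+1}}q_t\,dt$. Let $(y_k)$ be adapted with $y_0=0$, and define the residual
\[
r_k:=y_k-\sum_{j<k}\Big(hb(t_j,y,\bar q_j)+\int_{t_j}^{t_{j+1}}S(t_j,y,q_t)\,dW_t\Big).
\]
Then
\begin{equation}\label{stab}
|\E\Phi(\bar q,y)-\mathsf J(q)|\le C\big(\e+\E[1\wedge\max_k|r_k|]\big).
\end{equation}
To see this, let $\mathsf o$ be $\sqrt h$ plus the largest oscillation of $X^q$ over a grid interval. Fourth moments give $\E\mathsf o\le Ch^{1/4}\le C\e$. Put $\sD_k:=1\wedge\max_{j\le k}|X^q_{t_j}-y_j|$. On $[t_j,t_{j+1}]$, the coefficients at $(t,X^q)$ and at $(t_j,y)$ differ by at most $C(\sD_j+\mathsf o)$. So \eqref{gronwall} applies with $\rho=\e+\E[1\wedge\max|r_k|]$. The two payoffs differ by at most $C(\sD_n+\mathsf o)$, and \eqref{stab} follows.

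\medskip\noindent{\bf 2. Transition laws.} Let $g(x):=(1+|x|^4)^{1/4}-1$ and
\[
\phi^\e(x):=\big(\phi(x/\e),\ \e^{-1}\tanh(\e g(x/\e))\big).
\]
Then $\phi^\e$ is bounded and $\e^j\|D^j\phi^\e\|_\infty\le C$ for $1\le j\le4$. Fix a grid point $\theta$ before time $T$. Write $c^q$, $f^q$ and $\cL^q$ for $c$, $f$ and $\cL^{b,\Sigma}$ evaluated at $(\theta,q)$. We say that a finitely supported probability $\mu$ is \emph{compatible} with $q$ if
\begin{equation}\label{compat}
|(1+hc^q)\mu(\phi^\e)-h\cL^q\phi^\e|\le Ch .
\end{equation}
We claim the following.
\begin{itemize}
\item[(a)] For some $q$ and some compatible $\mu$, $\ u^h(\theta)\le(1+hc^q)\mu(\psi_\theta)+hf^q+Ch\e$.
\item[(b)] For every $q$ and some compatible $\mu_{\theta,q}$, $\ u^h(\theta)\ge(1+hc^q)\mu_{\theta,q}(\psi_\theta)+hf^q-Ch\e$.
\end{itemize}
For any $\lambda$, we have $\psi_\theta\le y+\lambda\cdot\phi^\e$ with $y:=\sup(\psi_\theta-\lambda\cdot\phi^\e)$. Monotonicity and \eqref{res} give
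\[
u^h(\theta)\le\sup_a\big\{(1+hc^a)y+h\lambda\cdot\cL^a\phi^\e+hf^a\big\}+Ch(|\lambda|+\e)=\sup_{(s,v)\in E}(s-\lambda\cdot v)+Ch\e .
\]
Here $E$ is the set of pairs
\[
\big((1+hc^a)\psi_\theta(x)+hf^a,\ \ (1+hc^a)\phi^\e(x)-h\cL^a\phi^\e+e\big),\qquad x\in\R^d,\ a\in A,\ |e|\le Ch .
\]
By \eqref{minimax} with $R$ large, $\mathrm{conv}E$ contains a point $(s,v)$ with $s\ge u^h(\theta)-Ch\e$ and $|v|\le h$. This point is an average over a finitely supported law of $(x,a,e)$. Let $q$ be the law of $a$, and let $\mu$ be the law of $x$ reweighted by $(1+hc^a)/(1+hc^q)$. This proves (a).

For a fixed $a$, the same argument with $-\psi_\theta$ and $-f^a$, using lower test functions, proves (b) for $q=\delta_a$. For general $q$, take $\mu_{\theta,q}:=\sum_aq(a)\frac{1+hc^a}{1+hc^q}\mu_{\theta,\delta_a}$.

Since $h|\cL^q\phi^\e|\le Ch\e^{-2}\le C$, the factor $1+hc^q$ can be removed from \eqref{compat}. Let $x$ have a compatible law, and put $\eta:=\e\chi(x/\e)-\E[\e\chi(x/\e)]$. Read \eqref{compat} component by component, using $|x-\chi(x)|\le g(x)$ and $h\le\e^4$. This gives
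\begin{equation}\label{decomp}
x=hb(\theta,q)+\eta+\varrho,\qquad\eta\text{ is a }\Sigma(\theta,q)\text{-increment},\qquad\E[1\wedge|\varrho|]\le Ch\e .
\end{equation}

\medskip\noindent{\bf 3. The upper bound.} The laws in (a) define a chain $X$, with controls $q_k$, such that $u^h(0,0)\le\E\Phi(q,X)+C\e$. It has finitely many trajectories, so it uses a finite set $A_0$. Let $\eta_k,\varrho_k$ be given by \eqref{decomp}, and put $S_k:=S(t_k,X,q_k)$.

Let $\pi$ be a fixed smooth probability density on the unit ball, rescaled to radius $\e$. If $\psi$ is $1$-Lipschitz, then \eqref{taylor} applies to $J=\int\psi(\cdot+z)\pi(z)dz$ with $\Lambda=C\e$. By Kantorovich duality, given $X_0,\dots,X_k$, the laws $\pi*N(0,hS_kS_k^\top)$ and $\pi*\mathrm{Law}(\eta_k)$ can be coupled at mean distance at most $Ch\e$.

We realize the chain as follows. Take a Brownian motion $W$ and an independent variable $\zeta_0\sim\pi$. Suppose that $\zeta_k\sim\pi$ is independent of $(X_0,\dots,X_k)$, and let $\Delta M_k:=S_k(W_{t_{k+1}}-W_{t_k})$. Given $X_0,\dots,X_k$ and $\zeta_k+\Delta M_k$, use the above coupling and fresh randomness to draw $(\Delta X_k,\zeta_{k+1})$. Its conditional law given $X_0,\dots,X_k$ is $\mu\otimes\pi$, which continues the induction, and
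\[
\E|\zeta_k+\Delta M_k-\zeta_{k+1}-\eta_k|\le Ch\e .
\]
Then $q_t:=q_k$ on $[t_k,t_{k+1})$ is a randomized control. For $y=X$, the residual is $r_k=\sum_{j<k}(\eta_j+\varrho_j-\Delta M_j)$. The terms $\zeta_j$ telescope and are bounded by $\e$, so $\E[1\wedge\max|r_k|]\le C\e$. Now \eqref{stab} gives $u^h(0,0)\le V+C\e$.

\medskip\noindent{\bf 4. The lower bound.} Fix a control $q$, and let $(Y_k)$ be the sequence whose residual is zero. Thus
\[
\Delta Y_k=hb(t_k,Y,\bar q_k)+\int_{t_k}^{t_{k+1}}\mathbf S\,dW,\qquad\mathbf S(t,W):=S(t_k,Y,q_t)\ \text{ on }[t_k,t_{k+1}).
\]
The functional $\mathbf S$ is simple, and $\bar\Sigma_k=\Sigma(t_k,Y,\bar q_k)$.

We define a device, with $X_0:=0$. At time $t_{k+1}$, it draws $\Delta X_k$ from the law $\mu_{(t_k,X),\bar q_k}$ of (b), and computes $\eta_k,\varrho_k$ as in \eqref{decomp}. This is measurable, because $X$ has finitely many possible trajectories. The covariance of $\eta_k$ is associated with $X$ rather than $Y$, and we correct it as follows. Let $S:=S(t_k,X,\bar q_k)$, $S':=S(t_k,Y,\bar q_k)$, $\rho:=|S-S'|+\e$, and
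\[
\Pi:=S^\top(SS^\top+\rho^2I)^{-1}S,\qquad\mathsf B:=S'S^\top(SS^\top+\rho^2I)^{-1},\qquad\mathsf C:=S'(I-\Pi^2)S'^\top .
\]
With a fresh Rademacher vector $\varsigma_k$, the device outputs
\[
\Delta N_k:=\mathsf B\eta_k+(h\mathsf C)^{1/2}\varsigma_k .
\]
We have $0\le\Pi\le I$ and $\mathsf BS=S'\Pi$. Writing $S'=S+(S'-S)$ shows that the operator norm of $\mathsf B$ is at most $3/2$. Since $\mathsf BSS^\top\mathsf B^\top+\mathsf C=S'S'^\top$, the vector $\Delta N_k$ is a $\bar\Sigma_k$-increment. Further, $S(I-\Pi)S^\top\le\rho^2I$, so $|S'(I-\Pi)^{1/2}|\le C\rho$. Hence $\mathrm{Tr}\,\mathsf C+|\mathsf BS-S|^2\le C\rho^2$. Conditionally on the whole past,
\begin{equation}\label{transfer}
\E_k|\Delta N_k-\eta_k|^2\le Ch\big(|S-S'|^2+\e^2\big).
\end{equation}

Feed this device with the Brownian motion of Proposition \ref{prop:track}. By (b) and by \eqref{stab},
\begin{equation}\label{two}
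u^h(0,0)\ge\E\Phi(\bar q,X)-C\e,\qquad\E\Phi(\bar q,Y)\ge\mathsf J(q)-C\e .
\end{equation}
It remains to compare $X$ and $Y$. We have $X-Y=N-M+R$, where
\[
R_k:=\sum_{j<k}\big(hb(t_j,X,\bar q_j)-hb(t_j,Y,\bar q_j)+\eta_j-\Delta N_j+\varrho_j\big).
\]
Let $\sD_k:=1\wedge\max_{j\le k}|R_j|$. Let $\mathsf e_k$ be the norm of $(N-M)^{t_k}$, taken as $\|\cdot\|$ or $\|\cdot\|_2$ according to the case. The coefficients at $(t_k,X)$ and at $(t_k,Y)$ differ by at most $C(\sD_k+\mathsf e_k)$. In both cases, Proposition \ref{prop:track} gives
\[
\E\,\mathsf e_n+\E\Big(h\sum_{k<n}\mathsf e_k^2\Big)^{1/2}\le C\e_* .
\]
The sum of the $\eta_j-\Delta N_j$ is a martingale. By \eqref{decomp} and \eqref{transfer}, we may therefore apply \eqref{gronwall} and obtain $\E\sD_n\le C\e_*$. It follows that $|\E\Phi(\bar q,X)-\E\Phi(\bar q,Y)|\le C\e_*$. By \eqref{two}, $u^h(0,0)\ge\mathsf J(q)-C\e_*$. Taking the supremum over $q$ completes the proof of \eqref{goal}. \qed

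\section{Conclusion}

Ordinary monotonicity and boundedness suffice for convergence on path space, provided that consistency is uniform on bounded sets. For Bellman equations, the truncation error alone determines the optimal exponent of the error on both sides. Two questions are not settled here. We do not know whether the logarithm in Theorem \ref{thm:rate} can be removed when the data are only Lipschitz in the supremum norm. We also obtain no rate for non-convex equations, because the coupling requires the covariance to be chosen from the observation alone.

\end{document}
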